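\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\La}{\Lambda}
\newcommand{\caS}{\mathcal{S}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\Arm}{\mathrm{Arm}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{{\bf Universality of the logarithmic scaling of heights
in two-dimensional Abelian sandpiles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotesize
\begin{quote}
{\bf Abstract}: We study the Abelian sandpile on two-dimensional lattices
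with a finite, rotation invariant set of steps. Apart from the square and
triangular lattices, these graphs are not planar. For every height, we
determine how its probability in a simply connected domain of size $n$
deviates from the bulk value, up to an error $O(n^{-2-\delta})$. On every
lattice the deviation is a combination of the same two expressions in the
conformal radius, one of which is logarithmic. For these lattices this
answers a question of Elvidge and J\'arai, and confirms a prediction of Jeng,
Piroux and Ruelle. The proof codes heights by spanning tree paths. Wilson's
algorithm shows that these paths rarely cross far from the site, and a
parity argument allows us to divide out the crossings near the site.
\end{quote}
\normalsize

\section{Introduction}
\label{sec:intro}

In the paper \cite{JPR06}, following \cite{PR05}, the height probabilities of
the Abelian sandpile were computed on the upper half plane of $\Z^2$. At
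distance $m$ from the boundary, the probability of the minimal height deviates
from its bulk value by a multiple of $m^{-2}$. For the other heights there is
also a term $m^{-2}\log m$. Jeng, Piroux and Ruelle conjectured that in any
geometry all heights are combinations of two fields, a conformally covariant
field and its logarithmic partner. This picture is expected to hold on all
sufficiently symmetric lattices; see \cite{PR18} for exact computations and
\cite{L26} for recent numerical evidence.

For the minimal height the prediction is well understood
\cite{BIP93,Durre,ACR25}. The most general result is that of Elvidge and
J\'arai \cite{EJ26}, who treat periodic graphs, planar or not, with a
rotational symmetry at every vertex. They ask whether their result extends to
the other heights \cite[Section 1.1, Question 1]{EJ26}. In the present paper
we give a positive answer for lattices with one vertex per period, in smooth
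simply connected domains with open boundary. We do not treat lattices with
several vertices per period, or closed boundaries.

The minimal height is given by a determinant on any graph. The other heights
depend on whether certain spanning tree paths join up far away. The existing
methods for computing such probabilities \cite{Pr94,JPR06,KW15,PR17,PR18} rely
on the fact that disjoint paths in a planar graph cannot cross. Most of our
work goes into doing without this fact.

Let us define the model. Let $\zeta$ be either $i$ or $e^{i\pi/3}$, and let
$\bL=\Z+\zeta\Z\subset\mathbb{C}$. Fix a finite set
$\Sigma\subset\bL\setminus\{0\}$ with $1\in\Sigma$ and $\zeta\Sigma=\Sigma$.
We write $x\sim y$ if $x-y\in\Sigma$, and put $q=|\Sigma|$. The two smallest
choices give the square and triangular lattices. All others, such as $\Z^2$
with diagonals, give non-planar graphs.

Let $\La\subset\bL$ be finite. A stable configuration is an element $\eta$ of
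$\{0,\dots,q-1\}^\La$. A site with at least $q$ particles topples by sending
one to each neighbour, and particles leaving $\La$ are lost. Repeatedly adding
a particle at a random site and stabilizing defines a Markov chain. Its
stationary measure $\nu_\La$ is uniform on the recurrent configurations
\cite{Dhar}.

Let $U\subset\mathbb{C}$ be the interior of a $C^\infty$ Jordan curve. The
\emph{conformal radius} of $U$ at $z$ is $r(z)=1/|\varphi'(z)|$, where
$\varphi$ maps $U$ conformally onto the unit disc and $\varphi(z)=0$.

\begin{theorem}
\label{thm:main}
There exist $\delta>0$ and constants $p_h,\alpha_h,\beta_h$, $0\le h<q$,
depending only on the lattice, with the following properties.

(1) Let $\La=\bL\cap nU$, $x\in\La$, $z=x/n$ and $R=n\,r(z)$. Then as
$n\to\infty$,
\begin{equation}
\label{e:main}
 \nu_\La(\eta_x=h)
 =p_h+\frac{\alpha_h}{R^2}\Big(\log R-\frac{|\nabla r(z)|^2}{16}\Big)
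  +\frac{\beta_h}{R^2}+O(n^{-2-\delta}),
\end{equation}
uniformly for $z$ in compact subsets of $U$.

(2) We have $\alpha_0=0$ and $\sum_h h\,\alpha_h<0$. In particular, the
logarithmic term is present on every lattice.
\end{theorem}

\begin{remark}
The case $h=0$ is due to \cite{EJ26}, where it is also shown that
$\beta_0>0$. Hence the $q$ deviations span a space of dimension exactly two,
as conjectured in \cite{JPR06}.
\end{remark}

\begin{remark}
Formally setting $R=2m$ and $|\nabla r|=2$ gives the form of the half plane
result of \cite{JPR06}. The gradient term shows that the higher heights are
not determined by the value of the conformal radius alone. Its ratio to the
logarithmic term depends neither on the height nor on the lattice.
\end{remark}

\section{Heights and spanning trees}
\label{sec:trees}

Throughout, $c,C,\delta$ are positive constants that may change from line to
line, and $\delta$ depends only on the lattice. We write $B(w,s)$ for the set
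of lattice points within distance $s$ of $w$, and $B(s)=B(0,s)$. Radii are
always assumed to exceed a large constant. By translation we take $x=0$, except
where stated.

\subsection{The coding by loops}

Identify $\bL\setminus\La$ to a sink $\varpi$, and let $\Pr_\La$ be the uniform
spanning tree measure of the resulting graph. Orient the tree towards
$\varpi$, so that each vertex carries an \emph{arrow}. The path of arrows from
$v$ is the \emph{branch} $\pi_v$; we let it end at a lattice point outside
$\La$. If $y\sim x$ and $x\in\pi_y$, then the part of $\pi_y$ up to $x$, closed
by the edge $xy$, is called a \emph{loop at $x$}. Loops of length two are
allowed. Let $m_x$ be the number of loops at $x$, and write $m=m_0$. The
following lemma goes back to Priezzhev \cite{Pr94}.

\begin{lemma}
\label{lem:coding}
We have $\nu_\La(\eta_0=h)=\E_\La f$, where
$f=\mathbf{1}_{\{m\le h\}}/(q-m)$.
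\end{lemma}

\begin{proof}
In the Burning Test a vertex burns once its height is at least the number of
its unburnt neighbours. A configuration is recurrent if and only if everything
burns, and on any graph with a sink there are as many recurrent configurations
as spanning trees \cite{Dhar,MD92}. Run the test without burning $0$, and let
$W$ be the set that remains. A configuration is recurrent and produces $W$ if
and only if three conditions hold. The heights outside $W$, lowered by the
number of neighbours in $W$, are recurrent on the complement of $W$. The heights
on $W\setminus\{0\}$ are recurrent on $W$ with sink $0$. Finally,
$\eta_0\ge\deg_W(0)$. Hence recurrent configurations with $\eta_0=h$ are
counted by forests rooted at $\varpi$ and $0$, in which the tree of $0$ contains
$m\le h$ neighbours of $0$. Such a forest extends to $q-m$ spanning trees by
adding an arrow at $0$.
\end{proof}

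\subsection{Determinants for arrows}

Let $\Delta u(v)=\sum_{v'\sim v}(u(v)-u(v'))$, and let $G_\La$ be the inverse
of $\Delta$ with zero boundary values. Let $G$ be the negative of the potential
kernel, normalized by $\Delta G(\cdot,z)=\delta_z$. We call a finitely supported
function a \emph{charge}, and say it is \emph{neutral} if it sums to zero.

For a configuration $\omega$ of arrows on a set $V$, put
$\nabla_\omega u(v)=u(v)-u(\omega(v))$, $v\in V$. Replacing the rows of $\Delta$
in $V$ by $\nabla_\omega$, the matrix-tree theorem gives
\begin{equation}
\label{e:det}
 \Pr_\La(\omega)=\det[\nabla_\omega G_\La]_{V\times V}.
\end{equation}
As $\La\uparrow\bL$ we obtain a translation invariant measure $\Pr$, given by
the same formula with $G$. If we condition $\Pr_\La$ on arrows $\xi$ off $V$,
then \eqref{e:det} holds with the Green function $G^\xi_\La$ of the chain that
follows the arrows of $\xi$ and moves as a random walk elsewhere. Wilson's
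algorithm \cite{Wilson}, run with this chain, samples the conditioned tree.

\subsection{Random walk estimates}

By \cite{FU96}, there is $c_*>0$ such that
$G(u,z)=-c_*\log|u-z|+\mathrm{const}+O(|u-z|^{-2})$, and each difference
improves the error by a factor $|u-z|^{-1}$. We freely use the Harnack
inequality and the difference estimates for harmonic functions
\cite[Section 6.3]{LL10}. We also use the following weak form of the Beurling
estimate \cite{LL04}:
\begin{equation}
\label{e:beurling}
\parbox{11.5cm}{If a path crosses the annulus $B(w,t)\setminus B(w,s)$, then a
random walk crosses this annulus, in either direction, before hitting the path
with probability at most $C(s/t)^\delta$.}
\end{equation}

Let $\La=\bL\cap nU$ and $K=G_\La-G$. Let $g$ be the continuum Green function
of $nU$, normalized so that $\kappa(u,z)=g(u,z)+\log|u-z|$ is smooth. For
$|u|\le cn$ and $z\in\La$,
\begin{equation}
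\label{e:K}
 K(u,z)=c_*\kappa(u,z)+\mathrm{const}+O(1/n).
\end{equation}
Each difference in $u$ improves the error by a factor $1/n$, and each difference
in $z$ by a factor $1/(1+\dist(z,\partial(nU)))$. Indeed, $K(u,\cdot)$ is
harmonic in $\La$, a smooth extension of $\kappa(u,\cdot)$ has discrete Laplacian
$O(n^{-4})$ there, and \eqref{e:K} holds just outside $\La$. The maximum
principle and the difference estimates give the claim, and the same argument
applies to differences in $u$.

As in \cite{EJ26}, we average over the rotated domains $\zeta^j\La$, and we
denote this average by a bar. Let $\varphi$ now be the conformal map of $nU$
onto the disc with $\varphi(0)=0$. Then
\[
 \kappa(u,z)=\log\big|1-\overline{\varphi(u)}\varphi(z)\big|
 -\log\Big|\frac{\varphi(z)-\varphi(u)}{z-u}\Big|.
\]
The last term is the real part of a holomorphic function, so its Taylor terms
of degrees one and two average to zero. So does the first order part of the
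error in \eqref{e:K}. Writing $u\cdot z$ for the Euclidean inner product, we get
\begin{equation}
\label{e:avg}
 \bar K(u,z)=\bar K(0,0)-\frac{c_*}{R^2}\,u\cdot z
 +O\big(n^{-3}(1+|u|+|z|)^3\big),\qquad |u|,|z|\le cn.
\end{equation}

\section{Strategy of the proof}
\label{sec:strategy}

Our error estimates share some tools with J\'arai \cite{J11}. There the heights are
read off from initial portions of tree branches, and the events on which these
portions do not suffice are controlled by Wilson's algorithm and the Beurling
estimate. In our problem long loops cannot simply be discarded, since they
produce the logarithm. We apply these tools instead to the way in which a long
loop crosses the branch to the sink.

Let $\rho$ be a small power of $n$, and condition on the tree edges in
$B(\rho)$. Typically, a loop at $0$ leaving $B(\rho)$ comes with exactly three
arms in this ball: two ends of the loop and the branch to the sink. Following
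Kenyon and Wilson \cite{KW15}, a sum of $2\times2$ minors of the Green function
counts such loops, weighted by a winding number. In a planar graph the total
weight is $\pm1$. We show that in general it is an \emph{odd} integer determined
by the edges in $B(\rho)$, up to an error caused by distant crossings. An odd
integer is not zero, so we can divide by it.

The error is much larger than $n^{-2}$, but we only need to know how it depends
on the domain. Section \ref{sec:local} shows that a function of the arrows in
$B(s)$ feels the domain only through a multiple of $R^{-2}$, up to a relative
error $(s/n)^3$. Section \ref{sec:arms} gives the arm estimates that make these
errors summable over scales. The winding identity is proved in Section
\ref{sec:winding}, and the two parts of Theorem \ref{thm:main} in Sections
\ref{sec:expansion} and \ref{sec:nonzero}.

\section{The influence of distant arrows}
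\label{sec:local}

Let $\omega$ be a configuration of arrows on $V\subset B(s)$ with
$\Pr(\omega)>0$. For a function $u$, define the charge
$\caS_\omega u=[\nabla_\omega G]_{V\times V}^{-1}\nabla_\omega u$ on $V$. Then
$u-G\caS_\omega u$ is constant along the arrows of $\omega$, and
$\caS_\omega1=0$.

\begin{lemma}
\label{lem:scatter}
If $u$ and $v$ are harmonic on $B(8s)$, then
$|\langle v,\caS_\omega u\rangle|\le C\sup_{B(8s)}|v|\,\osc_{B(8s)}u$.
\end{lemma}

\begin{proof}
Let $\mu=\caS_\omega u$ and $\psi=-G\mu$. Replacing $u$ by $-u$ if necessary, we
assume that $\mu$ has non-negative sum. Then $\psi$ is bounded below and harmonic
off $B(s)$. By recurrence it attains its infimum $\psi_0$ in $B(s)$. The
function $u+\psi$ is harmonic in $B(4s)$ for the chain following $\omega$. By
the minimum principle, there is a point $z$ with $4s<|z|\le5s$ and
$\psi(z)-\psi_0\le\osc u$. The Harnack inequality gives
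$0\le\psi-\psi_0\le C\osc u$ on $B(6s)\setminus B(2s)$.

Let $\chi$ be a smooth cutoff at scale $s$, equal to $1$ on $B(3s)$ and to $0$
off $B(5s)$. Then
$\langle v,\mu\rangle=-\langle\Delta(\chi v),\psi-\psi_0\rangle$. Here
$\Delta(\chi v)$ is supported in the above annulus and bounded by
$Cs^{-2}\sup|v|$.
\end{proof}

\begin{lemma}
\label{lem:expand}
Let $s\le t/C$. Let $J(u,z)$ be harmonic in each variable on $B(t)$, and
suppose that $|J(u,z)-J(0,z)|$ is bounded by a constant there. Then
\[
 \frac{\det[\nabla_\omega(G+J)]}{\det[\nabla_\omega G]}
 =1+\tr(\caS_\omega J)+O(s^3/t^3),
 \qquad \tr(\caS_\omega J)=O(s/t).
\]
Moreover, $|\tr(\caS_\omega J')|\le C\sup_{B(20s)^2}|J'|$ for every $J'$ that
is harmonic in each variable on $B(20s)$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff equal to $1$ on $B(12s)$ and to $0$ off $B(16s)$.
For $u$ harmonic on $B(20s)$, sum by parts in the identity
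$\chi u=(G+\mathrm{const})\Delta(\chi u)$, choosing the constant so that the
kernel is bounded at distance of order $s$. This gives
$u=\sum_{w\in B(20s)}u(w)H_w$ on $B(8s)$, where each $H_w$ is harmonic and
$O(s^{-2})$ on $B(8s)$. By Lemma \ref{lem:scatter}, the matrix
$Y(w,w')=\langle H_w,\caS_\omega H_{w'}\rangle$ has entries $O(s^{-4})$. We
have $\tr(\caS_\omega J')=\tr(YJ')$, which gives the last claim. The ratio of
determinants equals $\det(I+YJ)$, a determinant of size $O(s^2)$.

Since $\caS_\omega1=0$, we may assume $J(0,z)=0$. Put $\lambda=s/t$. On
$B(20s)^2$, the kernel $J(u,0)$ has rank one and is $O(\lambda)$, while
$J(u,z)-J(u,0)=O(\lambda^2)$. In a $k\times k$ minor of $YJ$, at most one column
can be taken from the rank one part. By Hadamard's inequality the minor is
therefore at most $(k+1)k^{k/2}(Cs^{-2})^k\lambda^{2k-1}$. There are at most
$(Cs^2)^k/k!$ principal minors of size $k$, and summing over $k\ge2$ gives
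$O(\lambda^3)$.
\end{proof}

\begin{corollary}
\label{cor:local}
(i) Let $\La\supset B(w,C_1s)$, where $C_1$ is a large constant. Under
$\Pr_\La$, conditioned on any arrows outside $B(w,C_1s)$, the law of the arrows
in $B(w,s)$ has density between $1/2$ and $2$ with respect to $\Pr$.

(ii) Let $\La=\bL\cap nU$, and let $\phi$ be a function of the arrows $\omega$
on $V\subset B(s)$, where $s\le cn$. Then
\[
 \overline{\E_\La\phi}
 =\E\phi-\frac{c_*}{R^2}\,\E\big[\phi\,\tr(\caS_\omega(u\cdot z))\big]
 +O\big(s^3n^{-3}\,\E|\phi|\big).
\]
\end{corollary}

\begin{proof}
(i) Take $w=0$ and $4t=C_1s$. We check that Lemma \ref{lem:expand} applies to
$J=G^\xi_\La-G$, which is harmonic in each variable on $B(t)$. Fix
$z\in B(t)$, and let $M$ be the maximum of $G^\xi_\La(\cdot,z)$ on
$B(3t)\setminus B(2t)$. By the maximum principle for the chain,
$G^\xi_\La(\cdot,z)\le M$ outside $B(2t)$. Hence
$M-G^\xi_\La(\cdot,z)+G_{B(4t)}(\cdot,z)$ is non-negative and harmonic in
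$B(4t)$. It is at most $C$ at the maximizing point, so by the Harnack inequality
it is bounded on $B(3t)$. Since $G_{B(4t)}(\cdot,z)-G(\cdot,z)$ has bounded
oscillation, so does $J(\cdot,z)$.

(ii) Apply Lemma \ref{lem:expand} with $J=K$, average over rotations, and
insert \eqref{e:avg}.
\end{proof}

\section{Arm estimates}
\label{sec:arms}

An \emph{inward arm} across the annulus $A(w;s,t)=B(w,t)\setminus B(w,s)$ is a
path of arrows from outside $B(w,t)$ to $B(w,s)$. An \emph{outward arm} goes in
the opposite direction. Let $\Arm_3(s,t)$ be the event that $A(0;s,t)$ is
crossed by three disjoint arms, one inward and two outward. Let $\Arm_4(s,t)$
be the event that there is in addition a fourth arm, of either kind, disjoint
from these. Both events depend only on the arrows in or next to the annulus. We
write $L$ for quantities bounded by $C(\log t)^C$.

\begin{proposition}
\label{prop:arms}
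We have $\Pr(\Arm_3(s,t))\le L(s/t)^2$ and
$\Pr(\Arm_4(s,t))\le L(s/t)^{2+\delta}$.
\end{proposition}

We start with a simple observation, which fixes the order in which we run
Wilson's algorithm:
\begin{equation}
\label{e:order}
\parbox{11.5cm}{If $P\subset\pi_z$ and $P'\subset\pi_{z'}$ are disjoint paths of
arrows, then either one of them is disjoint from the branch of the other, or one
branch contains both.}
\end{equation}
Indeed, if $P$ meets $\pi_{z'}$ and $P'$ meets $\pi_z$, then both endpoints lie
on both branches. If the endpoint of $P$ comes first, then it precedes all of
$P'$ on $\pi_{z'}$, so $P'\subset\pi_z$.

In the rest of this section $\La=B(Ct)$ with $C$ large. An \emph{$s$-ball} is a
ball $B(w,s)$ whose centre lies in $B(t)$, on a grid of spacing comparable to
$s$. We will also use the following fact:
\begin{equation}
\label{e:erase}
\parbox{11.5cm}{A random walk stopped on leaving $B(Ct)$ erases, in expectation,
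a bounded number of loops of diameter at least $ct$.}
\end{equation}
To see this, cut time into intervals during which the walk moves a distance
$ct/10$. Their expected number is bounded. Erasing a large loop removes all
surviving steps of some finished interval, and this can happen only once for
each interval.

The next lemma is a variant of Schramm's estimate on quasi-loops \cite{Schramm}.

\begin{lemma}
\label{lem:two}
Fix $z,z'\in\La$, possibly equal, and let $u\le t/C$. The expected number of
$u$-balls $B(w,u)$ for which $\pi_z\cup\pi_{z'}$ contains two disjoint inward
arms across $A(w;u,t)$ is at most $C$. For two disjoint outward arms it is at
most $C(u/t)^\delta$.
\end{lemma}

\begin{proof}
Each arm lies on one of the two branches. By \eqref{e:order}, we can order the
two walks of Wilson's algorithm so that either both arms are created by the
first walk, or the later arm is created entirely by the second. We sum over
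the two orders.

Call $B(w,u)$ \emph{marked} at a given time if a path joining it to the
complement of $B(w,t/2)$ lies on the finished branch, or lies on the current
loop-erasure and is followed there by a vertex outside $B(w,t)$. Select the
earliest minimal such path. The walk that creates the later arm visits the ball
while it is marked. If the arms are outward, then after its first visit
following the completion of the earlier arm, this walk leaves $B(w,t)$ without
hitting the selected path. Otherwise it would stop, or would erase the end of
the earlier arm.

Consider successive visits to a marked ball, separated by exits from $B(w,Cu)$.
By \eqref{e:beurling}, after each visit there is probability at least $1/2$ that
the walk stops, or erases a loop of diameter at least $t/3$, before it leaves
$B(w,Cu)$. One such occurrence is counted by a bounded number of balls. By
\eqref{e:erase}, the expected number of visits, summed over all balls, is
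bounded. This proves the first claim. After each visit, the probability of
leaving $B(w,t)$ without hitting the selected path is at most $C(u/t)^\delta$,
which proves the second.
\end{proof}

\begin{lemma}
\label{lem:flux}
Let $\pi$ be a path ending outside $B(w_0,5u)$, and let $\psi(y)$ be the
probability that a walk from $y$ leaves $B(w_0,5u)$ before hitting $\pi$. For
$s\le u/2$, the sum of $\max_{B(w,s)}\psi$ over the $s$-balls that meet $\pi$ and
have centre in $B(w_0,u)$ is at most $C$.
\end{lemma}

\begin{proof}
In $B(w_0,5u)$ the function $\mu=-\Delta\psi$ is non-negative and supported on
$\pi$. Pairing with a smooth cutoff gives $\mu(B(w_0,3u))\le C$. On $B(w,4s)$
write $\psi=\psi_0-G_{B(w,4s)}\mu$, with $\psi_0\ge\psi$ harmonic. Choose $cs$
vertices of $\pi$ in $B(w,3s)$ whose distances from $w$ differ pairwise by at
least $1$. The average of $G_{B(w,4s)}(\cdot,v)$ over these vertices is bounded
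uniformly in $v$, and $\psi$ vanishes on them. By the Harnack inequality,
$\max_{B(w,s)}\psi\le C\mu(B(w,4s))$. Now sum over $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arms}]
We may assume $s\le t/C$. By translation invariance and Corollary
\ref{cor:local}(i), it is enough to bound, under $\Pr_\La$, the expected number
of $s$-balls around which the event occurs. The required bounds are $L$ and
$L(s/t)^\delta$.

Let $\caN$ be a $(t/\log^2t)$-dense subset of $\La$, and let $\caN_w$ be an
$(s/\log^2t)$-dense subset of $B(w,3s)$, each with at most $L$ points. Run
Wilson's algorithm from one of these sets, and apply \eqref{e:beurling}
repeatedly to a further walk. We find that, except with probability
$O(t^{-10})$, every branch joins a branch from $\caN$ within distance $t/4$, and
every branch from $B(w,s)$ joins a branch from $\caN_w$ within distance $s$.
After changing $s$ and $t$ by constant factors, we may thus assume that each
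inward arm lies on the branch of a given point of $\caN$, and each outward arm
on the branch of a given point of $\caN_w\subset B(w,s)$. The choice of these
points costs a factor $L$. Let $\pi=\pi_z$ contain an inward arm.

\emph{Three arms.} Let $u$ be the smallest number of the form $2^js$ such that
$\pi$ contains two disjoint outward arms across $A(w;u,t)$, or $u\ge t/C$. By
Lemma \ref{lem:two}, the centres $w$ with a given value of $u$ are covered by
balls of radius $u/100$ whose expected number is at most $C(u/t)^\delta$. This
suffices if $u\le Cs$. Otherwise, by the minimality of $u$, at most one of the
outward arms meets $\pi$ before leaving $B(w,u/2)$. Hence the walk from some
$y\in\caN_w$ leaves $B(w,u/3)$ before hitting $\pi$. Given $\pi$, Lemma
\ref{lem:flux} bounds the expected number of such $w$ in each covering ball by
$L$. Summing over $u$ gives the first claim.

\emph{The fourth arm is outward.} Now two outward arms, lying on $\pi_y$ and
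$\pi_{y'}$ say, avoid $\pi$ until they leave $B(w,u/2)$. Apply \eqref{e:order}
to these initial pieces. Up to exchanging $y$ and $y'$, the walk from $y$ leaves
$B(w,u/3)$ before hitting $\pi$, and one of two things happens afterwards.
Either this walk returns to $B(w,s)$ before hitting $\pi$, or the walk from $y'$
also leaves $B(w,u/3)$ before hitting $\pi$. By \eqref{e:beurling} we gain a
factor $C(s/u)^\delta$, and $\sum_u(s/u)^\delta(u/t)^\delta\le L(s/t)^\delta$.

\emph{The fourth arm is inward.} Let it lie on $\pi_{z'}$, and put
$u=s(t/s)^{\delta/4}$, where $\delta\le1$. By Lemma \ref{lem:two}, the expected
number of $w$ for which both outward arms meet $\pi_z\cup\pi_{z'}$ before
leaving $B(w,u)$ is at most $C(u/s)^2(u/t)^\delta\le C(s/t)^{\delta/4}$. For any
other $w$, a walk from $\caN_w$ travels to distance $u/2$ avoiding
$\pi_z\cup\pi_{z'}$. Given these two branches, this has probability at most
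$L(s/u)^\delta$. The expected number of $w$ with two inward arms is bounded, by
Lemma \ref{lem:two}, and the second claim follows.
\end{proof}

\section{A winding identity}
\label{sec:winding}

Let $\La=\bL\cap nU$ with $N\le n\le4N$. Put $\rho=N^{\varepsilon}$ and
$\sigma=\rho^{1/2}$, where $\varepsilon>0$ is small and will be chosen in Section
\ref{sec:expansion}. Let $m^{(t)}$ be the number of loops at $0$ contained in
$B(t)$, and define $f^{(t)}$ as $f$, with $m^{(t)}$ in place of $m$.

From now on $\omega$ denotes the set of tree edges with both ends in
$B(\rho)\setminus\{0\}$. Its components are called \emph{clusters}. A
\emph{boundary vertex} is a vertex of $B(\rho)$ with a neighbour outside
$B(\rho)$, and a cluster is \emph{long} if it contains one. We call $\omega$
\emph{good} if
\begin{itemize}
\item[(i)] exactly three long clusters contain neighbours of $0$; and
\item[(ii)] no path in $\omega$ between two boundary vertices meets $B(\sigma)$.
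\end{itemize}
Otherwise $\omega$ is \emph{bad}.

Fix a good $\omega$ of positive probability. Choose neighbours $v_1,v_2,v_3$ of
$0$ in the three clusters; indices are taken modulo $3$. Form a network $H$ by
deleting $0$, the clusters that are not long, and the edges inside $B(\rho)$ that
are not in $\omega$, and then contracting each long cluster. Let $G_H$ be its
Green function, and let $\tau_H$ and $\tau$ be the numbers of spanning trees of
$H$ and of the original graph.

Let $\caF_i$ be the set of two-component spanning forests of $H$ in which $v_i$
is joined to $\varpi$, while $v_{i+1}$ and $v_{i+2}$ lie in the other component.
A tree extending $\omega$ has a loop leaving $B(\rho)$ exactly when it arises
from a forest in some $\caF_i$ by adding edges at $0$. Each forest in $\caF_i$
gives the same number $w_i\ge1$ of trees. The sum of $f-f^{(\rho)}$ over these
trees is a number $d_i$ depending only on $\omega$ and $i$, and $|d_i|\le C$.
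Thus
\begin{equation}
\label{e:three}
 \E_\La[(f-f^{(\rho)})\mathbf{1}_\omega]=\tau^{-1}\sum_id_i|\caF_i|.
\end{equation}

Draw the edges of $\bL$ as small generic perturbations of straight segments, so
that arcs cross transversally and pass through no further vertices. Choose a
generic point $z_0$ very close to $0$. Let $\theta(e)$ be the signed number of
crossings of the oriented edge $e$ with the ray $z_0+[0,\infty)$, and extend
$\theta$ additively to paths. For a forest in $\caF_i$, let $\gamma_i$ be the
lattice path in it from $v_{i+1}$ to $v_{i+2}$.

Let $Z$ be the number of triples $(y,y',v)$ with the following properties: $y$
and $y'$ are neighbours of $0$ with $0\in\pi_y$ and $0\notin\pi_{y'}$, and $v$ is
a vertex of $\pi_y$ before $0$ that lies outside $B(\sigma/2)$ and within a
fixed large distance $C_2$ of $\pi_{y'}$.

\begin{lemma}
\label{lem:parity}
There are integers $k_1,k_2,k_3$, depending only on $\omega$, such that
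$|k_i|\le\rho^C$, the sum $k=k_1+k_2+k_3$ is odd, and
$|\theta(\gamma_i)-k_i|\le CZ$ for every tree arising from $\caF_i$.
\end{lemma}

\begin{proof}
Let $P_j$ be the edge $0v_j$, followed by a fixed path in $\omega$ from $v_j$ to
a boundary vertex. Close $\gamma_i$ through $0$. By (ii), the edges of this loop
touching $B(\sigma)$ are those of $P_{i+1}$ and of the reversal of $P_{i+2}$.
Similarly, the edge $0v_i$ followed by $\pi_{v_i}$ agrees with $P_i$ on such
edges. Continue the latter curve to infinity, leaving the boundary of $nU$ along
a normal and then staying away from it.

The winding number of the loop around a point $z_i$ on the arc $0v_i$, very close
to $0$, is the signed number of its crossings with this curve. Let
$X_{jl}=-X_{lj}$ be the signed number of crossings of $P_j$ with $P_l$ in the
punctured disc of radius $3\sigma/4$. The crossings in this disc contribute
$X_{i+1,i}-X_{i+2,i}$, and there are at most $CZ$ others.

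The arcs $0v_1,0v_2,0v_3$ cut a small neighbourhood of $0$ into three sectors.
The winding numbers around $z_0$ and $z_i$ differ by $\epsilon_i=\pm1$ if $z_0$
lies in the sector bounded by $0v_{i+1}$ and $0v_{i+2}$, and by $\epsilon_i=0$
otherwise. We therefore set
\[
 k_i=\epsilon_i+X_{i+1,i}-X_{i+2,i}-\theta(0v_{i+1})+\theta(0v_{i+2}).
\]
In the sum over $i$, exactly one $\epsilon_i$ is non-zero, the crossing terms add
up to $2\sum_iX_{i+1,i}$, and the last two terms cancel.
\end{proof}

Choose a base vertex in each long cluster, taking $v_j$ in its own cluster. For
an edge $e$ of $H$, let $\theta'(e)$ be the value of $\theta$ on the path that
runs from the base vertex to $e^-$, along $e$, and from $e^+$ to the base vertex.
Then $|\theta'|\le\rho^C$, and $\theta'=\theta$ away from $B(\rho)$. Put
$u_j=G_H(v_j,\cdot)-G_H(v_3,\cdot)$ for $j=1,2$, and
\begin{equation}
\label{e:I}
 I=\sum_e\theta'(e)\,\big[u_1(e^-)u_2(e^+)-u_1(e^+)u_2(e^-)\big],
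\end{equation}
where each edge of $H$ is taken with one orientation.

By the all minors matrix-tree theorem \cite{Chaiken}, the quantity
\[
 \tau_H\big[G_H(a,e^-)G_H(b,e^+)-G_H(a,e^+)G_H(b,e^-)\big]
\]
is the signed number of two-component forests in which $a$ and $b$ are separated
from $\varpi$ and the path from $a$ to $b$ uses $e$. Multiply by $\theta'(e)$,
and sum over $e$ and over $(a,b)=(v_{i+1},v_{i+2})$. A forest in which all three
$v_j$ are separated from $\varpi$ contributes zero. Hence
\begin{equation}
\label{e:zipper}
 \tau_HI=\sum_i\sum_{\caF_i}\theta(\gamma_i).
\end{equation}
The same theorem shows that $|\caF_i|-\tau_HG_H(v_{i+1},v_{i+2})$ does not depend
on $i$.

Put $d=d_1+d_2+d_3$. Define $X=d\,(\theta(\gamma_i)-k_i)/(kw_i)$ on trees that
extend a good $\omega$ and arise from $\caF_i$, and $X=0$ on all other trees.
Since $|k|\ge1$, we have $|X|\le CZ$. The numbers $d_i-dk_i/k$ sum to zero, so
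\eqref{e:three} and \eqref{e:zipper} give
\[
 \E_\La[(f-f^{(\rho)}+X)\mathbf{1}_\omega]=D_\La(\omega)
 :=\frac{\tau_H}{\tau}\Big\{\frac dk\,I
 +\sum_i\Big(d_i-\frac{dk_i}{k}\Big)G_H(v_{i+1},v_{i+2})\Big\}.
\]
For $\rho\le t\le\infty$, let
\[
 \phi^{(t)}=f^{(\rho)}+(f^{(t)}-f^{(\rho)})\mathbf{1}_{\{\omega\text{ bad}\}}
 -X\mathbf{1}_{\{m^{(t)}>m^{(\rho)}\}}.
\]
This is a function of the arrows in $B(t)$, and we have the exact identity
\begin{equation}
\label{e:decomp}
 \E_\La f=\E_\La\phi^{(\infty)}+\sum_{\omega\text{ good}}D_\La(\omega).
\end{equation}

\begin{proposition}
\label{prop:error}
For $\rho\le t\le cN$ and $t\le t'\le\infty$, and $N$ large, we have
$\E_\La|\phi^{(t')}-\phi^{(t)}|\le t^{-2}\rho^{-\delta}$.
\end{proposition}

\begin{proof}
Let $\mathcal{A}$ be the event that some loop at $0$ leaves $B(t)$. Then
$|\phi^{(t')}-\phi^{(t)}|\le
C\mathbf{1}_{\mathcal{A}}(\mathbf{1}_{\{\omega\text{ bad}\}}+Z)$. On
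$\mathcal{A}$, the two ends of the loop and the branch $\pi_0$ realize $\Arm_3$
in every annulus between radii $C$ and $t$. By Corollary \ref{cor:local}(i), the
bounds of Proposition \ref{prop:arms} for disjoint concentric annuli can be
multiplied, after shrinking each annulus by a constant factor. Factors $L$ are
absorbed by decreasing $\delta$.

Suppose that $\mathcal{A}$ occurs and $\omega$ is bad. The three arms give paths
in three distinct long clusters, from neighbours of $0$ to boundary vertices. Put
$\sigma_1=\sqrt{\sigma\rho}$. We claim that there are four disjoint tree
crossings, including one inward and two outward arms, of an annulus with radii
comparable to $\sigma,\sigma_1$ or to $\sigma_1,\rho$. This is clear if (i) fails.
Otherwise a path $Q$ between boundary vertices contains a vertex
$v\in B(\sigma)$. It meets at most one of the three paths, say $P$. If
$v\notin P$, then one half of $Q$ is a fourth crossing. If $v\in P$, let $v'$ be
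the first vertex of $P$ on $Q$, counted from the centre. If $v'\in B(\sigma_1)$,
then the part of $Q$ leaving $P$ at $v'$ is a fourth crossing of the outer
annulus. If not, then $P$ crosses the inner annulus both before $v'$ and after
$v$. This proves the claim.

A tree path consists of two paths of arrows, so the fourth crossing is an arm
across half of its annulus, on the logarithmic scale. Thus $\Arm_4$ occurs in one
of four annuli, each with ratio of radii at least $c\rho^{1/8}$. It follows that
$\Pr_\La(\mathcal{A},\ \omega\text{ bad})\le Lt^{-2}\rho^{-\delta/8}$.

Next let $Z_s$ be the part of $Z$ with $s\le|v|<2s$. Condition on the arrows in
$B(s/4)$ and outside $B(8s)$. For given $y$ and $y'$, run Wilson's algorithm
first from $y'$ and then from $y$. Each vertex counted by $Z_s$ is visited by the
second chain, which then reaches $0$ before hitting $\pi_{y'}$. At every visit
to a vertex of this annulus within distance $C_2$ of $\pi_{y'}$, the chain has
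probability at least $c$ of hitting $\pi_{y'}$ in a bounded number of steps. So
the expected number of these visits is bounded. After each of them, the
probability of travelling a distance $s/2$ without hitting $\pi_{y'}$ is at most
$Cs^{-\delta}$, by \eqref{e:beurling}. The conditional expectation of $Z_s$ is
therefore at most $Cs^{-\delta}$, and for $s\le t$,
\[
 \E_\La[Z_s\mathbf{1}_{\mathcal{A}}]
 \le Cs^{-\delta}\,\Pr_\La\big(\Arm_3(C,s/8)\cap\Arm_3(16s,t)\big)
 \le Ls^{-\delta}t^{-2}.
\]
The second arm event is omitted if $16s>t$. The vertices with $|v|\ge t$ are
treated all at once in the same way, conditioning only on the arrows in
$B(t/4)$. They contribute at most $Lt^{-2-\delta}$. Summing over dyadic
$s\ge\sigma/2$ completes the proof.
\end{proof}

\section{The expansion}
\label{sec:expansion}

Write $\Phi=R^{-2}(\log R-|\nabla r|^2/16)$, with the gradient taken at the site.

\begin{proposition}
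\label{prop:D}
There are numbers $a,a',a''$, depending on $N$ but not on $U$ or on
$n\in[N,4N]$, such that
\[
 \sum_{\omega\text{ good}}\overline{D_\La(\omega)}
 =a+a'R^{-2}+a''\Phi+O(\rho^CN^{-9/4}).
\]
\end{proposition}

\begin{proof}
Fix a good $\omega$; all bounds below are uniform in $\omega$. We regard a
function on $H$ as a function on $\bL$, constant on each long cluster, with the
value at $v_3$ assigned to the deleted vertices.

\emph{Potentials.} Let $H_\infty$ be the network obtained when $\La=\bL$. Any two
of its vertices in $B(2\rho)$ are joined by a path of length $O(\rho)$. Hence a
neutral charge of $\ell^1$ norm one, supported there, has a finite energy
potential with oscillation at most $\rho^C$. Up to a constant, this potential is
$G\mu$, where $\mu$ is neutral, supported in $B(2\rho)$, and
$\|\mu\|_1\le\rho^C$. Let $\mu_j$ correspond in this way to
$\delta_{v_j}-\delta_{v_3}$, and let $b_j=\sum_v\mu_j(v)v$ be its dipole moment.

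Given $\psi$ harmonic on $B(3\rho)$, replace its values on $B(\rho)$ by
$\psi(0)$, and subtract the $H_\infty$-potential of the neutral charge that this
creates. We obtain a function $\psi+GQ\psi$ that is harmonic for $H_\infty$ in
$B(3\rho)$. Here $Q$ is linear, $Q\psi$ is neutral, and
$\|Q\psi\|_1\le\rho^C\osc_{B(3\rho)}\psi$. It follows that
\begin{equation}
\label{e:mu}
 u_j=G_\La\mu_j^\La,\qquad\text{where}\qquad
 \mu_j^\La=\mu_j+QK\mu_j^\La.
\end{equation}
The mixed differences of $K$ are $O(N^{-2})$. So for small $\varepsilon$ the last
equation is solved by iteration, and $\|\mu_j^\La-\mu_j\|_1\le\rho^CN^{-2}$.

\emph{The prefactor.} We have $\tau_H/\tau=\Pr_\La(\hat\omega)$, where
$\hat\omega$ is the event that the tree edges in $B(\rho)$ are those of $\omega$,
together with $0v_1$ and one specified edge from $0$ to each cluster that is not
long. These events are disjoint for distinct $\omega$. Let $\mathbf{J}$ denote
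the collection of first and second differences of $K$ at $(0,0)$. By Lemma
\ref{lem:expand} and Taylor expansion,
\begin{equation}
\label{e:pref}
 \Pr_\La(\hat\omega)
 =\Pr(\hat\omega)\big(1+\text{a linear function of }\mathbf{J}
 +O(\rho^CN^{-3})\big),
\end{equation}
with coefficients $O(\rho^C)$. The term of order $1/n$ in the linear function
vanishes. Indeed, $\hat\omega$ concerns unoriented edges, so by the transfer
current theorem \cite{BP93} its probability changes by $O(n^{-2})$ for fixed
$\rho$, in every domain.

\emph{The near part.} Split the sum \eqref{e:I} at distance $M=N^{3/4}$ from
$0$. For $|z|\le2M$, \eqref{e:K} and \eqref{e:mu} give
\[
 u_j(z)=G\mu_j(z)+K\mu_j(0)+(l_j+GQl_j)(z)+O\big(\rho^CN^{-3}(1+|z|)^2\big),
\]
and a difference in $z$ improves the error by a factor $1/(1+|z|)$. Here $l_j$ is
the linear function obtained by applying the mixed second differences of $K$ at
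$(0,0)$ to $b_j$. Up to an error $O(\rho^CN^{-3})$, the constant $K\mu_j(0)$ is
linear in $\mathbf{J}$, and it is $O(\rho^CN^{-1})$. Also,
$G\mu_j(z)=O(\rho^C(1+|z|)^{-1})$, with differences $O(\rho^C(1+|z|)^{-2})$.

Insert this into \eqref{e:I}. The product of the two constants $K\mu_j(0)$
cancels by antisymmetry. Hence the near part of $I$ is
\begin{equation}
\label{e:near}
 \text{a constant}+\text{a linear function of }\mathbf{J}+O(\rho^CN^{-3}M),
\end{equation}
with coefficients $O(\rho^C)$ that do not depend on the domain. The remaining sum
in $D_\La(\omega)$ has coefficients adding up to zero. It is therefore a
combination of $u_1(v_2)$ and $u_2(v_1)$, and also has the form \eqref{e:near}.
Multiplication by \eqref{e:pref} preserves this form. By \eqref{e:avg}, averaging
over rotations turns the linear function into a multiple of $R^{-2}$, up to an
error $O(\rho^CN^{-3})$.

\emph{The far part.} Let $g_j(z)=b_j\cdot\nabla_ug(0,z)$. For $|z|\ge M/2$,
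\eqref{e:K} and \eqref{e:mu} give $u_j=c_*g_j+O(\rho^C|z|^{-2})$. A difference
improves the error by a factor $1/s(z)$, where
$s(z)=\min\{|z|,1+\dist(z,\partial(nU))\}$. Moreover
$|g_j|\le\rho^Cs(z)|z|^{-2}$ and $|\nabla g_j|\le\rho^C|z|^{-2}$. Replacing $u_j$
by $c_*g_j$ thus changes each term of \eqref{e:I} by $O(\rho^C|z|^{-4})$.

Since $\Sigma$ is rotation invariant, the resulting sum is a Riemann sum for a
constant multiple of the flux of $g_1\nabla g_2-g_2\nabla g_1$ through the ray
$[M,\infty)$. The total error is $O(\rho^CM^{-3})$. This vector field is
divergence free and vanishes on the boundary, and its flux is conformally
invariant. In the unit disc, the potential of a dipole $b$ at the centre is
$(1/s-s)\,b\cdot e^{i\vartheta}$ at the point $se^{i\vartheta}$. So with
$t=|\varphi(M)|$, the flux equals
\[
 \frac{\det(b_1,b_2)}{R^2}\int_t^1\Big(\frac1s-s\Big)^2\frac{ds}{s}
 =\frac{\det(b_1,b_2)}{R^2}\Big(\frac1{2t^2}+2\log t-\frac{t^2}{2}\Big).
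\]
Write $\varphi(z)=\varphi'(0)z(1+a_1z+a_2z^2+\cdots)$. Differentiating the
formula $(1-|\varphi|^2)/|\varphi'|$ for the conformal radius gives
$|a_1|^2=|\nabla r|^2/(4R^2)$. The rotation average of $(Rt)^{-2}$ is
$M^{-2}+|a_1|^2+O(MN^{-3})$. Hence the averaged flux is
\[
 \det(b_1,b_2)\Big(\frac1{2M^2}+\frac{2\log M}{R^2}-2\Phi+O(MN^{-3})\Big).
\]
In this part the prefactor can be replaced by $\Pr(\hat\omega)$, at the cost of a
relative error $O(\rho^CN^{-2}M^{-2})$.

All errors are $O(\rho^CN^{-9/4})\Pr(\hat\omega)$, and
$\sum_\omega\Pr(\hat\omega)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Choose $\varepsilon$ so small that $\rho^C\le N^{1/8}$ in Proposition
\ref{prop:D}. Let $t_j=2^j\rho$, and let $t_*$ be the largest $t_j$ not exceeding
$N^{1-\varepsilon'}$. We take $\varepsilon'>0$ small enough that Proposition
\ref{prop:error} gives
$\E_\La|\phi^{(\infty)}-\phi^{(t_*)}|\le N^{-2-\delta}$.

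Write $\phi^{(t_*)}$ as $f^{(\rho)}$ plus the increments
$\phi^{(t_{j+1})}-\phi^{(t_j)}$. By Proposition \ref{prop:error} and Corollary
\ref{cor:local}(i), the $j$-th increment has $L^1(\Pr)$ norm at most $2t_j^{-2}$.
Apply Corollary \ref{cor:local}(ii) to each term. The errors add up to
$O((\rho^3+t_*)N^{-3})$.

The left hand side of \eqref{e:decomp} does not change when $\La$ is rotated.
Averaging that identity and using Lemma \ref{lem:coding}, we obtain numbers
$p(N),\alpha(N),\beta(N)$, independent of the domain, such that
\begin{equation}
\label{e:N}
 \nu_\La(\eta_0=h)=p(N)+\alpha(N)\Phi+\beta(N)R^{-2}+O(N^{-2-\delta}),
 \qquad N\le n\le4N.
\end{equation}
All estimates are uniform over translates of $U$ whose boundary stays at a fixed
positive distance from $0$.

Compare \eqref{e:N} for $N$ and for $2N$, when $U$ is the unit disc and
$n=2N,3N,4N$. The functions $1$, $s^{-2}$ and $s^{-2}\log s$ are linearly
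independent on $\{2,3,4\}$. Hence the increments of $p$, $\alpha$ and $\beta$
from $N$ to $2N$ are $O(N^{-2-\delta})$, $O(N^{-\delta})$ and
$O(N^{-\delta}\log N)$, respectively. The three sequences therefore converge at
these rates along powers of $2$, and \eqref{e:main} follows with a smaller
$\delta$.
\end{proof}

\section{The logarithmic term does not vanish}
\label{sec:nonzero}

Let $\gamma$ be an oriented simple cycle, possibly of length two, and let
$E_{\gamma,x}$ be the event that $\gamma$ is a loop at $x$. For a kernel $A$,
write $A_\gamma$ for its restriction to $\gamma$. By Cramer's rule and row
operations, \eqref{e:det} becomes
\begin{equation}
\label{e:cycle}
 \Pr_\La(E_{\gamma,x})
 =\det(G_\La)_\gamma\;\big((G_\La)_\gamma^{-1}1\big)(x).
\end{equation}
The last factor is the equilibrium charge of $\gamma$. Put
$w(\gamma)=\sum_{x\in\gamma}\Pr(E_{\gamma,x})$. We write $\sum_{[\gamma]}$ for
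sums over translation classes of cycles.

We relate these loops to those erased by a random walk, whose statistics were
studied in \cite{DD97}. Suppose that a walk is started at $z$ and stopped on
leaving $\La$. The expected number of times that its current loop-erasure is a
given self-avoiding path $\lambda$, and its next step is a given one, equals
$\det(G_\La)_\lambda$; see \cite[Chapter 9]{LL10}. Take $\lambda$ to be a path
$\lambda'$ followed by $\gamma$. The determinant factors as
$\det(G_\La)_\gamma\det(G_{\La\setminus\gamma})_{\lambda'}$. Summing over
$\lambda'$ and the entry point gives
\begin{equation}
\label{e:erased}
 \E[\text{number of times $\gamma$ is erased}]
 =\det(G_\La)_\gamma\;\Pr[\text{the walk hits }\gamma].
\end{equation}

\begin{lemma}
\label{lem:loops}
(i) We have $\sum_{[\gamma]}w(\gamma)(\diam\gamma)^2=\infty$.

(ii) Fix $\varepsilon>0$ and let $\La=B(n)$. There is a vertex $x\in B(n/2)$ at
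which the expected number of loops of diameter exceeding $\varepsilon n$ is at
most $C(\varepsilon)n^{-2}$.
\end{lemma}

\begin{proof}
(i) Let $\La=B(Ct)$. With probability at least $c$, a walk from $0$ follows a
thin tube in $B(t)$ that makes one loop of size comparable to $t$, and hits its
earlier loop-erasure where the tube crosses itself. This follows from the
invariance principle and \eqref{e:beurling}. So by \eqref{e:erased}, the sum of
$\det(G_\La)_\gamma$ over $\gamma\subset B(t)$ with $\diam\gamma\ge ct$ is at
least $c$. The equilibrium charge of each such $\gamma$ has total mass at least
$c$. By \eqref{e:cycle} and Corollary \ref{cor:local}(i), the classes with
$ct\le\diam\gamma\le2t$ have total weight at least $ct^{-2}$. Now sum over
scales.

(ii) A cycle that meets $B(n/2)$ and has diameter exceeding $\varepsilon n$ is
hit by the walk from $0$ with probability at least $c(\varepsilon)$. By
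\eqref{e:erased} and \eqref{e:erase}, the sum of $\det(G_\La)_\gamma$ over these
cycles is bounded. An equilibrium charge gives bounded mass to $B(n/2)$, since
$G_\La\ge c$ there. Sum \eqref{e:cycle} over $\gamma$ and $x\in B(n/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
For $h=0$ the function $f$ only depends on whether $0$ is a leaf. Hence
$\alpha_0=0$ by Corollary \ref{cor:local}(ii).

By Lemma \ref{lem:coding}, the mean height at $x$ is $(q-1+\E_\La m_x)/2$. In
view of part (1), it suffices to find $x\in B(n/2)$ such that, for $\La=B(n)$,
\begin{equation}
\label{e:goal}
 n^2(\E_\La m_x-\E m)\to-\infty.
\end{equation}

We compute the coefficient in Corollary \ref{cor:local}(ii) for the events
$E_{\gamma,x}$. Let $A=G_\gamma+\mathrm{const}$, with the constant so large that
$A$ is positive definite. Put
\[
 e=\frac{A^{-1}1}{\langle1,A^{-1}1\rangle},\qquad
 Y=A^{-1}-\langle1,A^{-1}1\rangle\,ee^{\mathsf T}.
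\]
Then $Y1=0$ and $\Pr(E_{\gamma,x})=\det A\,(A^{-1}1)(x)=w(\gamma)e(x)$. The
derivative of $\det A\,(A^{-1}1)(x)$ in the direction of a kernel $J$ is
\[
 w(\gamma)\big[e(x)\tr(YJ)-(YJe)(x)\big].
\]
Take $J(u,z)=(u-x)\cdot(z-x)$ and sum over $x\in\gamma$. Each of the two terms
contributes $w(\gamma)\Pi(\gamma)$, where $\Pi(\gamma)=\sum_j\langle z_j,Yz_j\rangle$
and $z_1,z_2$ are the coordinate functions.

The quantity $\langle z_j,Yz_j\rangle$ is the supremum of
$\langle\mu,z_j\rangle^2/\langle\mu,G\mu\rangle$ over neutral charges $\mu$ on
$\gamma$. Choose a coordinate in which $\gamma$ has extent comparable to its
diameter. Spread a unit positive charge evenly over the upper third of this
extent, and a unit negative charge over the lower third. Then
$\langle\mu,G\mu\rangle\le C$, so $\Pi(\gamma)\ge c(\diam\gamma)^2$.

Let $m'_x$ count the loops at $x$ of diameter at most $\varepsilon n$. Apply
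Corollary \ref{cor:local}(ii) to each of them. The sum over these loops is
invariant under rotation of the domain about $x$, so for $x\in B(n/2)$,
\[
 \E_\La m'_x-\E m'_0
 =\sum_{[\gamma]:\,\diam\gamma\le\varepsilon n}w(\gamma)
 \Big(-\frac{2c_*\Pi(\gamma)}{R^2}
 +O\Big(\frac{(\diam\gamma)^3}{n^3}\Big)\Big).
\]
For a small fixed $\varepsilon$, each bracket is at most
$-c(\diam\gamma)^2n^{-2}$. By Lemma \ref{lem:loops}(i), $n^2$ times the sum tends
to $-\infty$. Since $\E m\ge\E m'_0$, choosing $x$ as in Lemma
\ref{lem:loops}(ii) gives \eqref{e:goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACR25} D.~Adame-Carrillo and W.M.~Ruszel:
The fermionic DGFF and its scaling limit logCFT. Preprint (2025).

\bibitem{BIP93} J.G.~Brankov, E.V.~Ivashkevich and V.B.~Priezzhev:
Boundary effects in a two-dimensional Abelian sandpile.
J.~Phys.~I {\bf 3} (1993), 1729--1740.

\bibitem{BP93} R.~Burton and R.~Pemantle:
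Local characteristics, entropy and limit theorems for spanning trees and domino
tilings via transfer-impedances. Ann.~Probab.~{\bf 21} (1993), 1329--1371.

\bibitem{Chaiken} S.~Chaiken:
A combinatorial proof of the all minors matrix tree theorem.
SIAM J.~Algebraic Discrete Methods {\bf 3} (1982), 319--329.

\bibitem{Dhar} D.~Dhar:
Self-organized critical state of sandpile automaton models.
Phys.~Rev.~Lett.~{\bf 64} (1990), 1613--1616.

\bibitem{DD97} D.~Dhar and A.~Dhar:
Distribution of sizes of erased loops for loop-erased random walks.
Phys.~Rev.~E {\bf 55} (1997), R2093.

\bibitem{Durre} M.~D\"urre:
Conformal covariance of the Abelian sandpile height one field.
Stochastic Process.~Appl.~{\bf 119} (2009), 2725--2743.

\bibitem{EJ26} M.W.~Elvidge and A.A.~J\'arai:
Scaling and partial universality of the height zero probability in the 2D Abelian
sandpile. arXiv:2607.26169 (2026).

\bibitem{FU96} Y.~Fukai and K.~Uchiyama:
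Potential kernel for two-dimensional random walk.
Ann.~Probab.~{\bf 24} (1996), 1979--1992.

\bibitem{J11} A.A.~J\'arai:
Rate of convergence estimates for the zero dissipation limit in Abelian
sandpiles. arXiv preprint (2011).

\bibitem{JPR06} M.~Jeng, G.~Piroux and P.~Ruelle:
Height variables in the Abelian sandpile model: scaling fields and correlations.
J.~Stat.~Mech.~(2006), P10015.

\bibitem{KW15} R.W.~Kenyon and D.B.~Wilson:
Spanning trees of graphs on surfaces and the intensity of loop-erased random walk
on planar graphs. J.~Amer.~Math.~Soc.~{\bf 28} (2015), 985--1030.

\bibitem{LL04} G.F.~Lawler and V.~Limic:
The Beurling estimate for a class of random walks.
Electron.~J.~Probab.~{\bf 9} (2004), 846--861.

\bibitem{LL10} G.F.~Lawler and V.~Limic:
\emph{Random Walk: A Modern Introduction}. Cambridge University Press (2010).

\bibitem{L26} Q.~Liu, J.-N.~Herre, P.~Baruah, S.~Dreizler, C.~Karrasch,
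W.~Ruszel and D.~Schuricht:
Universal correlations in the Abelian sandpile model. arXiv:2609.10352 (2026).

\bibitem{MD92} S.N.~Majumdar and D.~Dhar:
Equivalence between the Abelian sandpile model and the $q\to0$ limit of the Potts
model. Physica A {\bf 185} (1992), 129--145.

\bibitem{PR05} G.~Piroux and P.~Ruelle:
Logarithmic scaling for height variables in the Abelian sandpile model.
Phys.~Lett.~B {\bf 607} (2005), 188--196.

\bibitem{PR17} A.~Poncelet and P.~Ruelle:
Multipoint correlators in the Abelian sandpile model.
J.~Stat.~Mech.~(2017), 123102.

\bibitem{PR18} A.~Poncelet and P.~Ruelle:
Sandpile probabilities on triangular and hexagonal lattices.
J.~Phys.~A {\bf 51} (2018), 015002.

\bibitem{Pr94} V.B.~Priezzhev:
Structure of two-dimensional sandpile. I. Height probabilities.
J.~Stat.~Phys.~{\bf 74} (1994), 955--979.

\bibitem{Schramm} O.~Schramm:
Scaling limits of loop-erased random walks and uniform spanning trees.
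Israel J.~Math.~{\bf 118} (2000), 221--288.

\bibitem{Wilson} D.B.~Wilson:
Generating random spanning trees more quickly than the cover time.
Proc.~28th ACM Symposium on the Theory of Computing (1996), 296--303.

\end{thebibliography}

\end{document}
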